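# Equivariant stretching of scalar curvature, fixed-point obstructions, and Gromov's strong conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that an invariant metric can be stretched equivariantly, with arbitrarily small loss of spectral scalar curvature, until a classifying map has arbitrarily small energy. We deduce that positive scalar curvature kills the equivariant KO-class of every proper cocompact spin action, which proves a conjecture of Guo and Mathai. We also obtain Lefschetz obstructions in all degrees for noncompact fixed-point sets. Finally, using the spectral Urysohn width theorem, we prove Gromov's strong conjecture for torsion-free groups in dimensions at least five, with no spin assumption.

## 1. Introduction

Hochs [H] proved an averaged Lefschetz formula for isometries with noncompact fixed-point sets and proposed it as an obstruction to positive scalar curvature (psc). The underlying question is how much equivariant topology psc forces to vanish. The classical answers assume that an assembly map is injective, which fails in general [O3]. The best results without this assumption are the following.

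- Closed oriented psc manifolds are *rationally* inessential [O1]. Uniformly psc $n$-manifolds have bounded Urysohn $(n-2)$-width [O2]. On a universal cover, this width bound is not an equivariant statement.
- For *free* cocompact spin actions, psc kills the Dirac class in $KO_n^\Gamma(\underline E\Gamma)$ [MWXYZ].
- For actions with fixed points, Guo and Mathai conjectured that psc kills all higher localised $\hat A$-genera [GM, Conjecture 1.1]. Their conjecture was proved for classes generated in degrees at most two and conjugacy classes of polynomial growth [GM, Gu].

The proofs in [O1, MWXYZ] deform the universal cover through families of non-invariant metrics. Our main tool produces one invariant metric. Let $\lambda(g,V)$ be the lowest eigenvalue of $-4\Delta_g+\mathrm{Scal}_g+V$ on invariant functions.

**Theorem A.** *Let a discrete group $\Gamma$ act properly, cocompactly and isometrically on a connected manifold $(M,g_0)$. For all $K,\varepsilon>0$ there are an invariant metric $g$ and a smooth equivariant map $u$ from $M$ to the unit sphere of $\ell^2\Gamma$, with compactly supported coordinates, such that*
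$$\lambda(g,-K|du|_g^2)\ge\lambda(g_0,0)-\varepsilon .$$

Write $\mathrm{AS}_\Phi$ for the Atiyah–Segal–Singer integrand of a spin isometry $\Phi$ on its fixed-point set.

**Theorem B.** *Let a discrete group $\Gamma$ act properly and cocompactly on a connected spin $n$-manifold $M$ and on its spin structure. If $M$ has an invariant psc metric, its Dirac class maps to zero in $KO^\Gamma_n(\underline E\Gamma)$. Consequently, for every $\gamma\in\Gamma$ with centraliser $\Gamma_\gamma$ and every $c\in H^*(\Gamma_\gamma;\mathbb C)$,*
$$\int_{M^\gamma/\Gamma_\gamma}\mathrm{AS}_\gamma\wedge c=0 .$$

Taking $c$ from $H^*(\underline B\Gamma)$ proves the Guo–Mathai conjecture. For free actions we obtain a new proof of the vanishing theorem of [MWXYZ].

**Theorem C.** *Let $M$ be a complete connected spin manifold of even dimension $n$ with $\mathrm{Scal}\ge\kappa>0$ and $\mathrm{Ric}\ge-\ell$. There is $R=R(n,\kappa,\ell)$ with the following property. Let $\varphi$ be an isometry with spin lift $\Phi$, and put $N_R=\{x:d(x,\varphi x)\le R\}$. Let $\mathcal U$ be a locally finite cover of $N_R$ by relatively compact open subsets, such that each subset of diameter at most $R$ lies in a member. Let $\nu:N_R\to|\mathcal U|$ be a canonical map to the nerve. Then*
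$$\int_{M^\varphi}\mathrm{AS}_\Phi\wedge\nu^*c=0\qquad\text{for all }c\in H^*_c(|\mathcal U|;\mathbb C).$$

For example, if $d(x,\varphi x)\to\infty$, the fixed-point contributions sum to zero.

The scale $R$ is necessary. Give $\mathbb R^4$ a rotationally symmetric psc metric with a cylindrical end, and let $\varphi=-\mathrm{id}$. The displacement is bounded below outside a ball, but the single fixed point contributes $\pm1/4$. This example also shows that the psc corollary of [H] needs an additional hypothesis.

**Theorem D.** *Let $M$ be a closed connected psc manifold of dimension $n\ge5$ with torsion-free fundamental group $\Gamma$. Then the classifying map $M\to B\Gamma$ is homotopic to a map into the $(n-2)$-skeleton. In particular, $M$ is integrally inessential.*

This is the strong form of Gromov's conjecture [Gr]. It was known under assumptions on $\Gamma$; see, for example, [BD]. Projective spaces show that torsion must be excluded.

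Theorem D uses the main theorem of the preprint [O2], quoted in Section 7. Theorems A–C use only classical results.

## 2. The general stretching theorem

Let $G$ be a discrete group or a compact Lie group, with a Haar measure. Suppose it acts properly, cocompactly and isometrically on a connected $n$-manifold $(M,g_0)$. Metrics and potentials are invariant, so elliptic and parabolic theory applies as on a closed manifold.

Let $J$ be a finite set and $\hat M=M\times J$. For a function $h$ on $\hat M$ put
$$[h](x)=\sum_{j\in J}\int_Gh(\gamma^{-1}x,j)\,d\gamma .$$
Integration over $M/G$ is normalised by $\int_{M/G}[h]=\int_{\hat M}h$.

Fix $A\ge1$ and smooth functions $F,b$ on $\hat M$. Assume that $F\ge0$ is proper with bounded derivatives of every positive order, that $0\le b\le1$, and that
$$|dF|_{g_0}\le1,\quad \operatorname{supp}b\subset\{F\le A\},\quad [b^2]=1,\quad[|db|_{g_0}^2]\le A,\quad[e^{-AF}]\le A.\tag{2.1}$$

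**Theorem 2.1.** *For $K,\varepsilon>0$ there is $r_*=r_*(n,A,K,\varepsilon)$ such that the following holds. For every smooth invariant $V$ there are an invariant metric $g$ with $g_0\le(n+1)g$ and a smooth $u\ge0$ on $\hat M$, supported in $\{F\le r_*\}$, with*
$$[u^2]=1,\qquad \lambda\big(g,V-K[|du|_g^2]\big)\ge\lambda(g_0,V)-\varepsilon .$$

We also regard $u$ as the equivariant map $x\mapsto(u(\gamma^{-1}x,j))_{\gamma,j}$ into the unit sphere of $L^2(G\times J)$. For Theorem A, take $J$ a point, $b^2$ a cut-off function for the action, and $F$ a smoothing of half the distance from a point. Then (2.1) holds for large $A$, because orbits grow at most exponentially.

The proof rests on an alternative. Either stretching the metric increases $\lambda$ at a definite rate, or the Bakry–Émery tensor is almost positive in $L^1$. In the second case a nonlinear resolvent equation produces a map of small energy. A small Ricci–DeTurck term lets us iterate these moves without singularities.

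We borrow Perelman's variation formula [P], the square-root embeddings of Besson–Courtois–Gallot, and the entropy–drift–growth inequality of Guivarc'h and Kaimanovich. The trace of the inverse metric is also used as a finite budget in [O1].

## 3. The alternative

A *pair* $(g,f)$ consists of an invariant metric and an invariant function such that $d\mu=e^{-f}d\mathrm{vol}_g$ has mass one on $M/G$. Put $\mathrm{Ric}_f=\mathrm{Ric}+\operatorname{Hess}f$. Let $\mathcal W_r$ be the set of smooth $w$ on $\hat M$ with
$$0\le w\le2,\qquad\operatorname{supp}w\subset\{F<r+2\},\qquad[w^2]\ge1/3.$$

**Proposition 3.1.** *For $\varepsilon,\delta>0$ there are $r\ge2A$ and $\eta>0$, depending only on $n,A,\varepsilon,\delta$, with the following property. Suppose a smooth pair satisfies $g_0\le(n+2)g$ and $\mathrm{Ric}_f\ge\varepsilon g_0-kg$, where $k\ge0$ is continuous and invariant and $\int_{M/G}k\,d\mu\le\eta$. Then some $w\in\mathcal W_r$ has $\int_{\hat M}|dw|^2d\mu<\delta$.*

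*Proof.* Constants $C$ depend only on $n,A,\varepsilon$. For large $r$ put
$$\mathcal N=Ae^{A(r+2)},\qquad L=r^2\mathcal N,\qquad\eta=(8rL^2\mathcal N)^{-1}.$$
Then $[1_{F\le r+2}]\le\mathcal N$. We also use a parameter $\vartheta\downarrow0$. The symbol $o(1)$ refers to this limit with everything else fixed.

**Step 1: the equation.** By doubling, embed $\{F\le r+2\}$ in a closed manifold $N$. Extend $g$ and $f$ arbitrarily, extend $b$ by zero, and extend $F$ with values greater than $r+2$. Unmarked integrals are over $(N,\mu)$.

Choose a smooth function $v\ge\vartheta$ with $|v'|\le1$, with $v\ge r/4$ on $[0,r/2]$, and with $v=\vartheta$ on $[r,\infty)$. Put $Q=8(n+2)v(F)^{-2}$. Then
$$|dQ|^2\le Q^3/2,\qquad Q\le C/r^2\ \text{ on }\{F\le r/2\}.$$

Choose a smooth concave function $a$ with $a(s)=s$ on $[0,L]$ and $a'=\vartheta$ on $[2L,\infty)$. Put $H(\xi)=\int_0^{|\xi|}a$. For a function $q$ write $p=e^q$, $H=H(\nabla q)$ and $Y=a(|\nabla q|)\nabla q/|\nabla q|$. Then
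$$|Y|^2\le\min\{2H,\ \langle Y,\nabla q\rangle,\ 8L^2+4\vartheta H\},\qquad\operatorname{tr}(\nabla Y\circ\nabla Y)\ge|d|Y||^2.\tag{3.1}$$
For the last inequality, take a frame with $e_1$ parallel to $\nabla q$. Then $\nabla Y=\operatorname{diag}(d_i)\operatorname{Hess}q$, where $d_1=a'$ and $d_i=a/|\nabla q|\ge d_1$ for $i>1$. Hence $\sum d_id_jq_{ij}^2\ge d_1^2\sum_j q_{1j}^2$.

Put $p_0=b^2+\vartheta^3(1-b^2)$ and solve
$$r\operatorname{div}_\mu(pY)=(1+rQ)p-p_0.\tag{3.2}$$
Equivalently, $\operatorname{div}_\mu Y+\langle\nabla q,Y\rangle=h$, where $h=h_1+Q$ and $h_1=(1-p_0/p)/r$.

A smooth solution exists by the continuity method, replacing $(p_0,Q)$ by $(1-t+tp_0,tQ)$. Indeed, the maximum principle gives $\vartheta^3/(1+r\max Q)\le p\le1$. The equation is uniformly elliptic with quadratic gradient growth, so the estimates of [LU, Chapter 4] apply. The linearisation is invertible because $\partial h/\partial q>0$.

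Integrating (3.2) gives $\int(1+rQ)p=1+o(1)$. In particular, $\int_{F\ge r}p=o(1)$.

**Step 2: Bochner's formula.** The divergence of $Y$ for the measure $p\mu$ is $h$, and $\operatorname{Hess}q(Y,Y)=Y(H)$. The integrated Bochner formula for this measure is therefore
$$\int p\big(\mathrm{Ric}_f(Y,Y)+\operatorname{tr}(\nabla Y\circ\nabla Y)\big)=-\int p\,(Y(h)+hH).$$
By convexity of $H$,
$$-rp\,(Y(h_1)+h_1H)=p_0\big(H+\langle Y,\nabla\log p_0-\nabla q\rangle\big)-pH\le p_0H(\nabla\log p_0)-pH .$$
Moreover $\int p_0H(\nabla\log p_0)\le2\int|db|^2\le C$.

Next, $\int pY(Q)=-\int phQ$ and $phQ\ge pQ^2-p_0Q/r$. Hence
$$-\int p\,(Y(Q)+QH)\le\int p\big(2|dQ||Y|-Q^2-\tfrac12Q|Y|^2\big)+\frac1r\int p_0Q\le\frac Cr+o(1),$$
since the first integrand on the right is nonpositive.

By (3.1), the negative part of the curvature contributes at most $8L^2\mathcal N\eta+o(1)+o(1)\int pH$. Also $dF(Y)^2\le g_0(Y,Y)$ on $\{F<r\}$. For small $\vartheta$ we conclude that
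$$\int_{F<r}p\,dF(Y)^2+\int p\,|d|Y||^2+\frac1r\int p|Y|^2\le\frac Cr.\tag{3.3}$$

**Step 3: drift and entropy.** Test (3.2) against $\tilde F=\min(F,r)$. By (3.3),
$$\int(1+rQ)p\tilde F\le C\sqrt r .$$
Splitting the domain at $F=r/2$ then gives
$$r\int Qp\le Cr^{-1/2}.\tag{3.4}$$

Now test against $q^*=\max(q,-2Ar)\le0$. On $\{F\ge r/2\}$ we have $|q^*|\le4A\tilde F$. On $\{F\le r/2\}$ we have $rQ\le1$ and $p|q|\le ApF+e^{-AF}$. Therefore
$$\int_{q>-2Ar}p|Y|^2\le\frac1r\int(1+rQ)p|q^*|\le Cr^{-1/2}.\tag{3.5}$$

**Step 4: removing the truncation.** Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
$$\zeta=\chi(2|Y|/L-1)\,\chi(F-r),\qquad\beta=1-\zeta^2,\qquad z=p\zeta^2 .$$
By (3.3),
$$\int p\beta+\int p|d\zeta|^2\le C/L^2+o(1).\tag{3.6}$$
Testing (3.2) against $p\beta$ gives
$$\int\beta p^2|Y|^2\le\frac1r\int p\beta+\int p^2|Y||d\beta|\le C/L+o(1).$$
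Where $\zeta\ne0$ we have $Y=\nabla q$, so $pY-\nabla z=\beta pY+p\nabla\beta$. Thus
$$\int|pY-\nabla z|^2\le C/L+o(1).\tag{3.7}$$

**Step 5: the translates of $z$ nearly cover.** Let $s=(1-[z])_+$, an invariant Lipschitz function. Let $\|\cdot\|$ denote the norm of $L^2(M/G,\mu)$. Test (3.2) against $\chi_1s$, where $\chi_1=\chi(F-r-1)$:
$$\int\chi_1s\,(p_0-p-rQp)=r\int p\langle Y,\nabla(\chi_1s)\rangle .$$
Since $[b^2]=1$, the left side is at least $\|s\|^2-\int p\beta-r\int Qp$. Also $\int\langle\nabla z,\nabla s\rangle=-\|\nabla s\|^2$. By (3.7), the right side is at most
$$r\Big(-\|\nabla s\|^2+\sqrt{\mathcal N(C/L+o(1))}\,\|\nabla s\|\Big)+o(1)\le C/r+o(1).$$
With (3.4) and (3.6), this gives $\|s\|^2\le Cr^{-1/2}$ for small $\vartheta$.

**Step 6: the function $w$.** Put $w_1=(\sqrt p-e^{-Ar})_+\zeta$ and $m=[w_1^2]^{1/2}$. By (3.5) and (3.6), $\int|dw_1|^2\le Cr^{-1/2}$. Furthermore,
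$$|dm|^2\le[|dw_1|^2],\qquad(1-m)_+\le s+e^{-Ar}\sqrt{\mathcal N}.$$
The function $w=w_1+(1-m)_+b$ therefore has energy at most $Cr^{-1/2}$. It satisfies $[w^2]\ge m^2+(1-m)_+^2\ge1/2$. Take $r$ large and mollify $w$. ∎

For a $C^1$ pair, $\mathcal E(g,f)=\mathrm{Ric}_f-\varepsilon g_0$ is a distribution of order one. Its pairing with a $C^1$ tensor is continuous in the $C^1$ topology.

**Proposition 3.2.** *For $\varepsilon,\delta,r$ as above there is $\theta\in(0,1]$ such that every $C^1$ pair with $g_0\le(n+1)g$ admits $w\in\mathcal W_r$ and a smooth invariant tensor $0\le P\le2g$ with*
$$\int_{M/G}\langle\mathcal E(g,f),P\rangle\,d\mu+\theta\int_{\hat M}|dw|^2d\mu<2\theta\delta.\tag{3.8}$$

*Proof.* Put $\theta=\eta/((n+2)A)$. First let the pair be smooth, with $g_0\le(n+2)g$. Let $k$ be the negative part of the lowest eigenvalue of $\mathcal E$.

If $\int k\,d\mu\le\eta$, use $P=0$ and Proposition 3.1. Otherwise, smooth functional calculus applied to $\mathcal E$ gives $0\le P\le g$ with $\int\langle\mathcal E,P\rangle d\mu<-\eta$, and we use $w=b$. In both cases the left side of (3.8) is less than $\theta\delta$, and the energy of $w$ is at most $\max(\delta,(n+2)A)$.

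For a $C^1$ pair, define a mollifier $\mathcal J_i$ by convolving with a kernel $\rho_i$ of scale $1/i$ in charts, patching, and summing over $G$. Let $(g_i,f_i)$ be the mollified pair, renormalised. We claim that
$$\mathcal E(g_i,f_i)-\mathcal J_i\mathcal E(g,f)\to0\quad\text{uniformly.}$$
In a chart, $\mathcal E=\alpha(g)\partial^2g+\partial^2f+(\text{first-order terms})$. Each locally convolved metric $\tilde g$ satisfies $|\tilde g-g|=O(1/i)$, $|\partial\tilde g-\partial g|=o(1)$ and $|\partial^2\tilde g|=o(i)$. The same holds for $f$, so patching contributes $o(1)$.

The remaining commutator at $x$ pairs $\partial(\partial g-\partial g(x))$ with the function $(\alpha(\tilde g(x))-\alpha(g(y)))\rho_i(x-y)$ of $y$. This function has bounded $W^{1,1}$ norm and support of radius $1/i$. Uniform continuity of $\partial g$ proves the claim.

Choose $(P_i,w_i)$ for $(g_i,f_i)$. Apply the transpose of $\mathcal J_i$ to the contravariant tensor density $P_i^\sharp d\mu_i$, and write the result as $P^\sharp d\mu$. The transpose preserves positivity, so $0\le P\le(1+o(1))g$. For large $i$, the choice $(P,w_i)$ satisfies (3.8). Finally, approximate $P$ in $C^1$ by smooth nonnegative tensors. ∎

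## 4. Proof of Theorem 2.1

Fix $\varepsilon,\delta,r,\theta$ as above. Put $\psi=e^{-2AF}$ and $B=4e^{2A(r+2)}$, so that $w^2\le B\psi$ for $w\in\mathcal W_r$.

A *state* $(g,p)$ is a smooth invariant metric with $\operatorname{tr}_gg_0<n+1$, together with a smooth function $p$ on $\hat M$. We require that $p/\psi$ has a positive lower bound, and that $p$ and each of its derivatives are $O(\psi)$. Define
$$\mathcal V=V-\varepsilon\operatorname{tr}_gg_0-[|d\sqrt p|_g^2],\qquad\Lambda(g,p)=\lambda(g,\mathcal V).$$
The normalised positive ground state $e^{-f/2}$ defines a pair $(g,f)$.

**Lemma 4.1.** *There is $\tau=\tau(n)\in(0,1]$ such that, for every state $(\bar g,\bar p)$ and every $\iota>0$, some state $(g,p)$ satisfies*
$$\max\operatorname{tr}_gg_0\le\max\operatorname{tr}_{\bar g}g_0+\iota,\qquad\sup p/\psi\le\sup\bar p/\psi+\theta\tau B+\iota,$$
$$\min[p]\ge\min[\bar p]+\theta\tau/3,\qquad\Lambda(g,p)\ge\Lambda(\bar g,\bar p)-2\theta\tau\delta-\iota .$$

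*Proof.* Let $W^k=g^{ab}(\Gamma^k_{ab}-\bar\Gamma^k_{ab})$ be the DeTurck vector field. For small $\sigma>0$ put
$$\Box=\partial_t-\sigma g^{ab}\bar\nabla_a\bar\nabla_b,$$
which equals $\partial_t-\sigma(\Delta_g+W)$ on functions. Starting at $(\bar g,\bar p)$, consider
$$\partial_tg=\sigma(-2\mathrm{Ric}+\mathcal L_Wg)+P,\qquad\Box p=\theta w^2 .$$
The controls $0\le P\le4\bar g$ and $w\in\mathcal W_r$ are smooth in space and piecewise constant in time, and $P$ is invariant. Constants $C$ may depend on the initial data, but not on $\sigma$ or the controls.

**Estimates independent of the controls.** Multiply $g,\bar g,P$ by $\sigma^{-1}$. For small $\sigma$, the background is nearly Euclidean on unit balls. By the Ricci–DeTurck formula [Sh], $h=g-\bar g$ then satisfies
$$\partial_th=g^{ab}\bar\nabla_a\bar\nabla_bh+O(|\bar\nabla h|^2)+O(\sigma)+P,\qquad h(0)=0 .$$
As long as $|h|$ is below a small dimensional constant and $|\bar\nabla h|\le1$, the inhomogeneous terms are bounded by $C(n)$. The maximum principle gives $|h|\le C(n)t$. Interior parabolic $W^{2,1}_q$ estimates, with $q$ large, bound the parabolic $C^{1,1/2}$ norm of $h$ by $C(n)$. Interpolation gives $|\bar\nabla h|\le C(n)t^{1/3}$.

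These bounds close on a dimensional interval $[0,\tau]$, and Schauder estimates continue the solution across it. In the original scale,
$$\tfrac12\bar g\le g\le2\bar g,\qquad|\bar\nabla g|\le\sigma^{-1/2}.$$

Comparison with multiples of $e^{\pm C\sigma t}\psi$ bounds $p/\psi$ below and gives the asserted upper bound for small $\sigma$. Local parabolic estimates then bound the $C^{1,1/2}$ norm of $p$ by a multiple of $\psi$, uniformly in the controls. For each choice of controls, the higher derivatives are also $O(\psi)$. The bound on $\min[p]$ follows from $\Box[p]\ge\theta/3$.

**Evolution of $\Lambda$.** For any function $v$, Bochner's formula gives
$$\Box|dv|^2=-2\sigma|\operatorname{Hess}v|^2+2\langle dv,d\Box v\rangle-P(\nabla v,\nabla v).$$
By Nash's theorem, locally $g_0=\sum dv_i^2$ for fixed smooth functions $v_i$. These satisfy $|d\Box v_i|\le C\sigma(1+|\bar\nabla g|)$. Hence
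$$\Box\operatorname{tr}_gg_0\le C\sqrt\sigma-\langle P,g_0\rangle .$$
The maximum principle gives the asserted bound on the trace. Similarly,
$$\Box\frac{|dp|^2}p=-2\sigma p|\operatorname{Hess}\log p|^2-\frac{P(\nabla p,\nabla p)}p+\theta\Big(\frac{4w\langle dp,dw\rangle}p-\frac{w^2|dp|^2}{p^2}\Big)\le4\theta|dw|^2 .$$

Perelman's variation formula is $\Lambda'=\int_{M/G}(-\langle\mathrm{Ric}_f,\partial_tg\rangle+\partial_t\mathcal V)\,d\mu$. Write
$$-2\mathrm{Ric}+\mathcal L_Wg=-2\mathrm{Ric}_f+\mathcal L_{W+\nabla f}\,g .$$
Diffeomorphism invariance and $\int\langle\nabla f,\nabla\mathcal V\rangle d\mu=\int\Delta\mathcal V\,d\mu$ give
$$\Lambda'=\int_{M/G}\big(2\sigma|\mathrm{Ric}_f|^2-\langle\mathrm{Ric}_f,P\rangle+\Box\mathcal V\big)d\mu .$$
Consequently,
$$\Lambda'\ge-\int_{M/G}\langle\mathcal E(g,f),P\rangle d\mu-\theta\int_{\hat M}|dw|^2d\mu-C\sqrt\sigma.\tag{4.1}$$

**Choice of controls.** Fix $\sigma$ so small that the errors are below $\iota$ and the trace stays below $n+1$.

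In charts, $\mathrm{Scal}_g$ is the divergence of a $C^{1/2}$ field plus a bounded function, uniformly in the controls. Thus $\Lambda$ is uniformly bounded. The Harnack and $C^{1,\alpha}$ estimates [GT, Theorems 8.20 and 8.32] bound $f$ in $C^{1,1/2}$. All pairs that can occur therefore lie in a $C^1$-compact set $\mathcal K$ of pairs with $g\le2\bar g$ and $g_0\le(n+1)g$.

The path $(g,\mathcal V)$ in $C^1\times C^0$ stays in a fixed compact set and has a modulus of continuity independent of the controls. By compactness and uniqueness of the positive ground state, so does the path $(g,f)$ in $C^1\times C^1$.

Proposition 3.2 covers $\mathcal K$ by finitely many open sets, on each of which one fixed control satisfies (3.8). Use a Lebesgue number to divide $[0,\tau]$ into sufficiently short intervals. Choosing a control successively on each, we can make (3.8) hold at all times. Now integrate (4.1). ∎

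To prove Theorem 2.1, take $\delta=\varepsilon/(12K+18)$. Start with $g=g_0$ and with $p$ a very small multiple of $\psi$. Apply Lemma 4.1 $m$ times, where $2K+2\le m\theta\tau/3\le2K+3$. With small enough errors, we reach a state with
$$[p]\ge2K+2,\qquad p\le B'\psi,\qquad\Lambda(g,p)\ge\lambda(g_0,V)-(n+2)\varepsilon,$$
where $B'=(6K+9)B+1$.

The tails satisfy $[p1_{F\ge t}]\le AB'e^{-At}$. Hence for large $r_*=r_*(n,A,K,\varepsilon)$, the function $\tilde u=\chi(F-r_*+1)\sqrt p$ satisfies
$$[\tilde u^2]\ge2K,\qquad[|d\tilde u|^2]\le2[|d\sqrt p|^2]+2\varepsilon .$$
Put $u=\tilde u/[\tilde u^2]^{1/2}$. Radial projection in Hilbert space gives $K[|du|^2]\le[|d\sqrt p|^2]+\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/(n+3)$ finishes the proof. ∎

## 5. The equivariant Dirac class

### A dimension-free Bott element

Let $E$ be a Euclidean space and $S$ a graded Clifford module, with $c(y)$ odd, self-adjoint and $c(y)^2=|y|^2$. Choose a radial cutoff $0\le\rho\le1$ that vanishes near $0$ and equals $1$ for $|y|\ge1/4$. Put
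$$\mathbf n=c(y)/|y|,\qquad\Psi=\rho\mathbf n,\qquad\nabla=d+\tfrac12\rho\,\mathbf n\,d\mathbf n .$$
This connection is even and metric, and $\nabla\Psi=0$ for $|y|\ge1/4$. Its curvature and $\nabla\Psi$, evaluated on unit vectors, have operator norm at most a constant $C_0$ that is *independent of $\dim E$*.

For a smooth map $v:M\to E$, let $D_v$ be the Dirac operator twisted by $v^*(S,\nabla)$. For a function $s>0$, form the Callias operator $\mathcal B=D_v+s\Psi(v)$, using graded tensor products. The Lichnerowicz formula and Kato's inequality give
$$\|\mathcal B\xi\|^2\ge\int|d|\xi||^2+\Big(\frac{\mathrm{Scal}}4-C_0n|dv|^2+s^2\rho(v)^2-|ds|-C_0\sqrt n\,s|dv|1_{|v|<1/4}\Big)|\xi|^2.\tag{5.1}$$
In this section and the next we take $K=4C_0n$.

### A finite-dimensional model

All manifolds with $\Gamma$-action below are proper.

**Lemma 5.1.**

1. *Every finite proper $\Gamma$-complex maps equivariantly to a cocompact $\Gamma$-manifold without boundary.*
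2. *Let $Z$ be such a manifold, let $u$ be as in Theorem A, and let $\Xi\subset Z\times M$ be invariant and cocompact. There are a Euclidean $\Gamma$-bundle $E\to Z$ and a smooth equivariant family of contractions $e_z:\ell^2\Gamma\to E_z$, locally involving finitely many coordinates, with $e_z^*e_zu(x)=u(x)$ on $\Xi$. If $\Gamma$ acts freely on $Z$, one may take $E=Z\times\mathbb R^q$.*

*Proof.* By [LO1, Corollary 2.7], a finite proper $\Gamma$-complex carries a $\Gamma$-bundle whose fibres are positive multiples of the regular representations of the stabilisers.

(1) The group $\Gamma$ acts freely on the orthonormal frame bundle of this bundle. The quotient is a finite $O(k)$-complex, hence an equivariant retract of an open set in a representation. Pull back the $\Gamma$-cover to this open set and divide by the free $O(k)$-action. The result is a $\Gamma$-manifold containing the complex. Double a cocompact neighbourhood of the complex.

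(2) Cover $Z$ by finitely many orbits of slices. Over each slice, the relevant vectors $u(x)$ lie in a finite-dimensional coordinate subspace invariant under the stabiliser. Project onto that subspace, and embed it equivariantly and isometrically in a multiple of the above bundle. In the free case use the trivial bundle. Translate these maps and take their direct sum with invariant weights whose squares sum to one. ∎

### Proof of Theorem B

Apply Theorem A so that $\lambda(g,-K|du|^2)>0$. The positive ground state shows that the same lower bound holds for compactly supported test functions on $M$. The Dirac class $\alpha$ is unchanged by the change of metric.

Let $U\subset\ell^2\Gamma$ be the open $1/2$-neighbourhood of $u(M)$. If two balls $B(u(x),1/2)$ and $B(u(x'),1/2)$ meet, then $\langle u(x),u(x')\rangle>0$, so $d(x,x')$ is uniformly bounded. Take the union of these balls over a bounded set of points $x$ whose translates cover $M$. The translates of this union form a cover of $U$ with cocompact nerve.

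Lemma 5.1(1) therefore gives an equivariant map $\Theta:U\to Z$ to a connected cocompact Riemannian $\Gamma$-manifold. Put $j=\Theta u$. For some $R_1$,
$$|v-u(x)|<\tfrac12\ \Rightarrow\ d(\Theta v,jx)\le R_1,\qquad\langle u(x),u(x')\rangle>0\ \Rightarrow\ d(jx,jx')\le R_1.$$
We show that $j_*\alpha=0$, working in real Kasparov theory.

**Localisation near the diagonal.** Let $O\subset Z\times Z$ be an invariant tubular neighbourhood of the diagonal, of radius at most $1$. For a class $a\in KK^\Gamma_*(C_0(Z),\mathbb R)$, let
$$\operatorname{res}(a)\in\mathcal RKK^\Gamma_*(Z;C_0(O),C_0(Z))$$
be the restriction of $1\otimes a$.

Kasparov's local Bott element $\beta_Z$ is supported in $O$, and its product with the Dirac element $d_Z$ is the identity [K, Theorem 4.8]. Thus $a=(\beta_Z\otimes a)\otimes d_Z$, and the first product factors through $\operatorname{res}(a)$. It suffices to prove $\operatorname{res}(j_*\alpha)=0$.

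Apply Lemma 5.1(2) with $\Xi=\{d(z,jx)\le2R_1+2\}$. Replacing $E$ by $E\otimes\mathbb R^8$, we may assume that it is equivariantly spin of rank divisible by eight. Its Thom class $t_E$ is then invertible, and
$$\operatorname{res}(j_*\alpha)\otimes t_E=\xi\otimes_{C_0(M)}\alpha .$$
Here $\xi$ is represented by the spinor bundle of $E$ over $E\times M$, with endomorphism $\Psi(y-e_zu(x))$ at $(z,y,x)$. A function $\phi\in C_0(O)$ acts by $\phi(z,jx)$.

**Making the action independent of $x$.** Such a cycle is unchanged by restriction to an invariant open set outside which all the functions $\phi(1-\Psi^2)$ vanish. Restrict $\xi$ to
$$\mathcal O=\{(z,y,x):\ d(z,jx)<R_1+2,\ |y-e_zu(x)|<1/2\}.$$
On this set, $v_t=(1-t)u(x)+te_z^*y$ lies within $1/2$ of $u(x)$. Letting $\phi$ act by $\phi(z,\Theta v_t)$ gives a homotopy of cycles, because this function vanishes when $d(z,jx)>R_1+1$.

Define the open set
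$$\mathcal W=\{(z,y)\in E:\ e_z^*y\in U,\ (z,\Theta e_z^*y)\in O\}.$$
We claim that $(z,y)\in\mathcal W$ and $|y-e_zu(x)|<1/2$ imply $(z,y,x)\in\mathcal O$.

Choose $x'$ with $|e_z^*y-u(x')|<1/2$. Then $d(z,jx')\le R_1+1$, so $(z,x')\in\Xi$. Since $|e_z^*e_zu(x)-u(x')|<1$,
$$\langle u(x),u(x')\rangle=\langle e_z^*e_zu(x),u(x')\rangle>0 .$$
Hence $(z,x)\in\Xi$. It follows that $|e_z^*y-u(x)|<1/2$ and $d(z,jx)\le R_1+1$, which proves the claim.

By restriction to $\mathcal O\cap(\mathcal W\times M)$, we see that $\xi$ is also represented over $\mathcal W\times M$. There $\phi$ acts by $\phi(z,\Theta e_z^*y)$, which does not depend on $x$.

**The product vanishes.** Over $\mathcal W$, consider the operators $\mathcal B$ with $v=y-e_zu$ and a small constant $s$. Since $|dv|\le|du|$, they are uniformly invertible by (5.1).

The family $\operatorname{sign}\mathcal B$ represents $\xi\otimes\alpha$. The connection condition follows from Rellich's lemma, since $\mathcal B$ is a bounded perturbation of the Dirac operator. For the positivity condition, put $R_t=(\mathcal B^2+t^2)^{-1}$ and use
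$$\{\operatorname{sign}\mathcal B,\Psi\}=\frac2\pi\int_0^\infty\big(R_t\mathcal B\{\mathcal B,\Psi\}\mathcal BR_t+t^2R_t\{\mathcal B,\Psi\}R_t\big)\,dt .$$
Here $\{\mathcal B,\Psi\}=2s\Psi^2+c(\nabla\Psi)$. The first term is nonnegative. The second vanishes at infinity after multiplication by $\phi$, so it contributes a compact operator.

Finally, $\operatorname{sign}\mathcal B$ is an invariant self-adjoint involution that commutes with $C_0(O)$. The cycle is degenerate, so $j_*\alpha=0$. Composing with $Z\to\underline E\Gamma$ proves the first assertion.

For the second, we may assume $n$ even, after crossing with the action of $\mathbb Z$ on $\mathbb R$. The equivariant Chern character identifies $K^0_\Gamma(Z)\otimes\mathbb C$ with $\bigoplus_{(\gamma)}H^{\rm ev}(Z^\gamma/\Gamma_\gamma;\mathbb C)$ [LO2]. Choose a class whose only component is the pullback of the even part of $c$. By the orbifold index theorem [Ka], its pairing with $j_*\alpha$ is the stated integral. ∎

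## 6. Noncompact fixed-point sets: proof of Theorem C

We may assume $M^\varphi\ne\emptyset$. The closure $G$ of $\langle\Phi\rangle$ is then a compact Lie group, and we give it Haar mass one.

Choose a maximal $1$-separated set $\{x_j\}$. By Bishop–Gromov, there are smooth $b_j\ge0$ supported in $B(x_j,2)$ with $\sum b_j^2=1$, and smoothings $F_j$ of $d(x_j,\cdot)/2$, satisfying the bounds (2.1) with $A=A(n,\ell)$. Let $r_*=r_*(n,A,K,\kappa/2)$. Let $R_0$ be a uniform strict upper bound for the diameters of the sets $\{F_j\le r_*\}$, and put $R=2R_0$.

**Reduction to a closed manifold.** Represent $c$ by a class supported in a compact set $L\subset|\mathcal U|$. Let $\Omega_1$ be a compact invariant set containing every member of $\mathcal U$ that is a vertex of a simplex meeting $L$. Let $\Omega_0$ be a compact invariant neighbourhood of $\Omega_1$ whose width is sufficiently large in terms of $n$ and $\kappa$.

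Double a larger connected invariant domain to obtain a closed spin $G$-manifold $X$, with a smooth equivariant folding map $\pi:X\to M$. Identify $\Omega_0$ with its first copy. Choose an invariant metric on $X$ that agrees with the given one near $\Omega_0$ and makes $\pi$ 1-Lipschitz. Choose an invariant $V\ge0$, vanishing on $\Omega_0$, with $\mathrm{Scal}+V\ge\kappa$.

Pull back $(b_j,F_j)$ for the finitely many $j$ with $b_j\circ\pi\neq0$. Theorem 2.1 gives $g,u$ with $\lambda(g,V-K|du|^2)\ge\kappa/2$. Moreover $u(x)\perp u(x')$ when $d(\pi x,\pi x')\ge R_0$.

By Peter–Weyl, project $u$ to a finite-dimensional subrepresentation so that $|u(x)-u(x')|\ge1$ still holds for all such pairs. Add an invariant coordinate $t$ equal to $0$ on $\Omega_0$ and to $1$ on its mirror copy. After complexifying, we have an equivariant map $u:X\to E$. Put $Y=E^G$.

**A class on the parameter space.** For $y\in Y$ let $S_y=\{x:|u(x)-y|<1/2\}$, and let $U=\{y:S_y\ne\emptyset\}$. The set $\pi(S_y)$ is invariant and has diameter at most $R_0$. It therefore lies in $N_R$.

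Take a locally finite partition of unity $(\rho_a)$ on $U$ subordinate to balls $B(u(x_a),1/2)$. Choose $O_a\in\mathcal U$ containing $N_R\cap\bar B(\pi x_a,R_0)$. If $\rho_a(y)>0$, then $\pi(S_y)\subset O_a$. Hence $\Theta=\sum\rho_a[O_a]$ maps $U$ to $|\mathcal U|$. On $X^\varphi$, the map $\Theta u$ is linearly homotopic to $\nu\pi$.

If $\Theta(y)\in L$, then $\pi(S_y)\subset\Omega_1$. The coordinate $t$ thus splits $\Theta^{-1}(L)$ into two disjoint closed subsets of $U$. Let $L_0$ be the one where $S_y\subset\Omega_1$, and let $\omega\in H^*(U,U\setminus L_0)$ be the corresponding part of $\Theta^*c$. On $X^\varphi$, the class $u^*\omega$ is $\nu^*c$ on the first copy, extended by zero.

**The family index.** Consider the operators $\mathcal B_y$ of Section 5, with $v=y-u$ and $S=\Lambda^*E$. Choose an invariant $s$ that is a small constant on $\Omega_1$, is a large constant outside $\Omega_0$, and satisfies
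$$|ds|_g\le s^2+\kappa/32 .$$
This is possible because $g_0\le(n+1)g$ and solutions of $s'=s^2+\kappa/32$ blow up in bounded time. The large constant absorbs $V$ and $|dt|^2$.

By (5.1), $\mathcal B_y$ is invertible whenever $\{|u-y|\le1/4\}\subset\Omega_1$. When this set is empty, $\mathcal B_y$ remains invertible as constants are added to $s$. Therefore the family index $\xi\in K_G(U)$ is the push-forward along $X$ of the Bott class of $y-u(x)$, and it has compact support disjoint from $L_0$.

The equivariant families index theorem now gives
$$0=\int_U\omega\wedge\operatorname{ch}_\Phi\xi=C\int_{X^\varphi}\mathrm{AS}_\Phi\wedge u^*\omega=C\int_{M^\varphi}\mathrm{AS}_\Phi\wedge\nu^*c .$$
Here $|C|=|\det_{\mathbb C}(1-\Phi|_{Y^\perp})|\ne0$. ∎

## 7. Gromov's strong conjecture

We use the following result.

**Width theorem** [O2]. *Let $X$ be a complete connected Riemannian manifold of dimension $m\ge4$ with $-4\Delta+\mathrm{Scal}\ge1$ as a quadratic form. Then $X$ maps continuously to a simplicial complex of dimension at most $m-2$, with fibres of diameter bounded in terms of $m$ alone.*

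We apply it to a family of copies of $\tilde M$ over a parameter manifold, a device from [CGM] also used in [O1, MWXYZ]. Theorem A removes the dependence of the width on the dimension of that manifold.

### Graphs

Put $\mathrm{Scal}_f=\mathrm{Scal}+2\Delta f-|df|^2$. The bound $\mathrm{Scal}_f\ge c$ implies $-4\Delta+\mathrm{Scal}\ge c$. The next lemma is the weighted form of the Schoen–Yau graph construction [SY].

**Lemma 7.1.** *Let $(X,g)$ have bounded geometry, and let $f$ and $\phi$ be bounded with all their derivatives. Let $k$ be an odd diffeomorphism from an interval onto $\mathbb R$ with $\inf k'>0$, and let $T>0$. There is a function $v$, bounded with all its derivatives, with the following property. Put*
$$W=\sqrt{1+T^2|dv|^2},\qquad\mathbf v=T\nabla v/W,\qquad g'=g+T^2dv^2,\qquad f'=f+\log W.$$
*Then $g'^{-1}=g^{-1}-\mathbf v\otimes\mathbf v$ and*
$$\mathrm{Scal}_{f'}(g')\ge\mathrm{Scal}_f(g)+k(v-\phi)^2-2k'(v-\phi)\,|d\phi(\mathbf v)|.$$

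*Proof.* We solve $\operatorname{div}_\mu\mathbf v=h$, where $h=k(v-\phi)$. The graph of $Tv$ in $X\times\mathbb R$ has metric $g'$, unit normal $N=(\mathbf v,-1/W)$ and weighted mean curvature $h$. With $\rho=1/W$, the Jacobi equation for vertical translation and the Gauss equation read
$$\Delta'_f\rho+\big(|\mathrm{II}|^2+\mathrm{Ric}_f(N,N)+\mathbf v(h)\big)\rho=0,$$
$$\mathrm{Scal}_f(g')=\mathrm{Scal}_f(g)-2\mathrm{Ric}_f(N,N)-|\mathrm{II}|^2+h^2 .$$
Combining them gives
$$\mathrm{Scal}_{f'}(g')=\mathrm{Scal}_f(g)+|\mathrm{II}|^2+|d\log\rho|_{g'}^2+h^2+2\mathbf v(h).$$
The inequality follows because $\mathbf v(v)\ge0$.

For existence, apply the continuity method to $t\phi$ in uniform Hölder spaces, using the maximum principle at approximate extrema. At extrema of $v-\phi$ the equation bounds $|h|$. At minima of $\rho$ the Jacobi equation gives $k'\,\mathbf v(v-\phi)\le C$, which bounds $|dv|$. The equation is then uniformly elliptic, and higher estimates follow from [LU]. The linearisation is invertible because $\inf k'>0$. ∎

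### A bound independent of the parameter space

Let $(M,g_0)$ be closed and connected, with $\mathrm{Scal}\ge\kappa>0$ and fundamental group $\Gamma$.

**Proposition 7.2.** *There is $r_1=r_1(M,g_0)$ with the following property. Let $\hat Z\to Z$ be a $\Gamma$-cover of any closed connected Riemannian manifold, and let $X=(\tilde M\times\hat Z)/\Gamma$. Given a compact $\Omega\subset X$ and $L,\iota>0$, there is a complete metric on $X$ with $-4\Delta+\mathrm{Scal}\ge\kappa/4$ such that every path of length at most $L$ starting in $\Omega$ lifts to a path of diameter at most $r_1$ in $(\tilde M,g_0)$ and at most $\iota$ in $\hat Z$.*

*Proof.* We will choose a constant $m$ depending only on $(M,g_0)$. Apply Theorem 2.1 to $\tilde M$ with $K=8nm^2/\kappa$. Its ground state gives
$$\mathrm{Scal}_f(g)\ge\kappa/2+K|du|^2 .$$
Put $r_1=1+\operatorname{diam}\{F\le r_*\}$. Assume $\iota\le1$.

Choose a compactly supported cutoff $\omega$ on $X$ whose derivative along $\tilde M$ has $g_0$-norm at most one. Require $\omega=1$ on all points within $r_1+1$ of $\Omega$ along $\tilde M$ and within $2$ along $\hat Z$. Lemma 5.1(2), applied to $\operatorname{supp}\omega$, gives a compactly supported map $u'=e_zu(x):X\to\mathbb R^q$.

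Start with the metric $g\oplus T^2g_Z$. Below, $o(1)$ refers to $T\to\infty$.

**First pass.** Apply Lemma 7.1 successively to the $q$ coordinates of $u'$, with $k(s)=ms$. This gives $v:X\to\mathbb R^q$ with $|dv|\le\sqrt q/T$ in the new metric.

As in [O1], the inverse metrics telescope: $\sum\mathbf v_i\otimes\mathbf v_i$ is at most the initial inverse metric. The squared norms of the $\tilde M$-components of the $\mathbf v_i$ therefore sum to at most $n$. The total loss is
$$2m\sum_i|du'_i(\mathbf v_i)|\le2m\sqrt n\,|du|+o(1)\le K|du|^2+\kappa/8+o(1).$$
For large $T$, the new weighted scalar curvature is at least
$$\kappa/4+m^2|v-u'|^2.\tag{7.1}$$

**Second pass.** Define a function $\psi\geq0$ on $X$ by
$$\psi^2=\sum_\gamma\chi\big(F(\gamma^{-1}x)-r_*\big)\,(e_z^*v)_\gamma^2 .$$
On $\operatorname{supp}\omega$, both $|\psi-1|$ and $||v|-1|$ are at most $|v-u'|$.

Let $\beta\in[0,1]$ be a fixed smooth function of $(\psi^2,|v|^2)$. Take it to be $0$ when both arguments are within $0.1$ of $1$, and $1$ when either differs from $1$ by at least $0.2$. For large $T$ we have $|d\beta|\le C(n)$. On $\operatorname{supp}(\omega\beta)$ we have $|v-u'|\ge1/25$.

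Fix an embedding $y=(y_0,\dots,y_l)$ of $M$ in Euclidean space with $y_0=1$, and a small $\delta>0$ depending only on $y$ and $g_0$. The functions $\omega\beta y_i$ have gradients bounded by a constant $a=a(M,g_0)$.

Apply Lemma 7.1 to each of them with $k(s)=(2a/\delta)\tan(s/\delta)$. Since $k^2-2ak'=-(2a/\delta)^2$, the total loss is at most $C_1=(l+1)(2a/\delta)^2$. It occurs only on $\operatorname{supp}(\omega\beta)$. The constant $C_1$ does not depend on $m$, so we may take $m=25\sqrt{C_1}$. By (7.1), the final weighted scalar curvature is at least $\kappa/4$.

**Paths.** Consider a path of length at most $L$ starting in $\Omega$, for as long as it stays in $\{\omega=1\}$. Along it, $z$ and $v$ vary by $o(1)$. Each $\beta y_i$ varies by at most $\pi\delta+L/T\le4\delta$.

If $\beta\ge1/2$ initially, then $y$ varies by $O(\delta)$. For small $\delta$ the path stays over an evenly covered ball of $M$, and its lift has diameter at most one in $\tilde M$.

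Otherwise $\beta<1$ throughout, so $\psi^2>0.8$ and $|v|^2<1.2$. The vector $e_z^*v$ varies by $o(1)$. Since $0.8+0.8>1.2$, the cutoffs defining $\psi$ at any two points of the path have overlapping supports in $\Gamma$. The two points are therefore within $r_1$ in $\tilde M$.

In both cases the path cannot leave $\{\omega=1\}$. ∎

### Proof of Theorem D

**The obstruction.** Let $E^{(n-2)}$ be the $(n-2)$-skeleton of $E\Gamma$. We need an equivariant map $\tilde M\to E^{(n-2)}$.

The suspension spectrum $\mathbb E$ of the unreduced suspension of $E^{(n-2)}$ has a $\Gamma$-action, and $\pi_i\mathbb E=0$ for $i\le n-2$. It defines a twisted cohomology theory $h^*$ on spaces with a $\Gamma$-cover. The two poles define a natural Euler class $e\in h^0$, as in [KW].

By Freudenthal's theorem, the map from $E^{(n-2)}$ to the space of stable paths between the poles is $(2n-5)$-connected. Since $n\le2n-5$, it suffices to show that $e=0$ in $h^0(M)$.

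**A Thom class.** Choose an equivariant map $j:\tilde M\to P$ to a Rips complex of $\Gamma$. Take $P$ so large that every set of diameter at most $2r_1$ maps into one simplex. Since $\Gamma$ is torsion-free, it acts freely on $P$.

Embed $P/\Gamma$ in some $\mathbb R^d$, and let $Z$ be the double of a regular neighbourhood. Then $Z$ is stably parallelisable and retracts onto $P/\Gamma$. Let $\hat Z\supset P$ be the induced cover.

Collapsing the complement of a small Euclidean ball around $y\in P$ gives an invariant map $\tau:P\times\hat Z\to S^d$. The map $\tau_X(x,z)=\tau(jx,z)$ on $X=(\tilde M\times\hat Z)/\Gamma$ has compact support. It has degree $\pm1$ on each fibre of $\pi:X\to M$.

Choose a compact domain $\Omega\subset X$ whose interior contains every $(x,z)$ such that $\tau(y,z')\ne*$ for some $y$ in a simplex containing $jx$ and some $z'$ within distance $1$ of $z$.

**Factorisation.** Apply Proposition 7.2 with $\iota$ small and with $L$ greater than the width bound for dimension $n+d$ and curvature $\kappa/4$. The width theorem gives a finite open cover of $\Omega$ by sets of diameter less than $L$, with nerve $Q$ of dimension at most $n+d-2$.

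Each member lies over a small ball of $Z$, so it lifts to $\tilde M\times\hat Z$. Its lifts have diameter at most $r_1$ in $\tilde M$ and at most $\iota$ in $\hat Z$. The nerve $\tilde Q$ of the lifted cover is a $\Gamma$-cover of $Q$.

Choose points $(x_a,z_a)$ equivariantly in the lifted members. Linear interpolation of the $jx_a$ and centres of mass of the $z_a$ define an equivariant map $\tilde Q\to P\times\hat Z$. Its composite with the canonical map to $\tilde Q$ is homotopic to $(x,z)\mapsto(jx,z)$ along line segments and short geodesics.

Let $Q'\subset Q$ be the nerve of the cover restricted to $\partial\Omega$. By the choice of $\Omega$, the map $\tau_X:(\Omega,\partial\Omega)\to(S^d,*)$ factors up to homotopy through $(Q,Q')$, compatibly with the $\Gamma$-covers.

**Conclusion.** Since $\dim Q\le n+d-2$, the Atiyah–Hirzebruch spectral sequence gives $h^d(Q,Q')=0$. Hence $\tau_X\cdot\pi^*e=0$ in $h^d(\Omega,\partial\Omega)$.

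The vertical tangent bundle of $\pi$ is stably trivial, so Pontryagin–Thom integration along the fibres is defined. The projection formula gives
$$0=\pi_!(\tau_X\cdot\pi^*e)=\pi_!(\tau_X)\cdot e .$$
The class $\pi_!(\tau_X)$ in the stable cohomotopy ring of $M$ has degree $\pm1$. It is a unit, because elements of degree zero are nilpotent. Thus $e=0$. ∎
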